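\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\lkd}{\overline{\kappa}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmsans}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\def\pf{\noindent{\sc Proof. }}

\begin{document}

\title[Affineness of acyclic threefolds]{Acyclic threefolds, boundary
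complexes, and algebraic structures on $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smooth complex threefolds that have the rational cohomology of a
point, by means of \emph{harmonic functions} on the dual complex of their
boundary. We prove that such a threefold is affine if it is not of log general
type. This is a three-dimensional version of a theorem of Fujita on surfaces,
and it has no analogue in higher dimensions. As a consequence, every algebraic
variety that is biholomorphic to $\C^3$ is affine.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth complex algebraic variety is also a complex manifold and a
topological space, and one would like to know which of its algebraic
properties can be read from these poorer structures. In general, affineness is
not one of them. In Serre's example, an extension of an elliptic curve by the
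additive group has only constant regular functions and yet is biholomorphic to
$\C^*\times\C^*$ (see \cite[VI.3.2]{Ha}). Neeman \cite{Ne} showed that even a
quasi-affine Stein threefold need not be affine. These examples have
non-trivial cohomology, and so they leave room for two questions. We call a
variety $X$ \emph{acyclic} if $H^i(X,\Q)=0$ for all $i>0$.

\emph{The Topological Problem:} is a smooth acyclic variety of dimension $n$
affine?

\emph{The Analytic Problem:} is a variety that is biholomorphic to $\C^n$
affine?

The second problem is a weak form of a conjecture of Zaidenberg, according to
which such a variety should be isomorphic to affine space
(\cite[Zaidenberg's list, 2.5]{Op}). For $n=2$ it is answered by the work of
Ramanujam \cite{Ra}, Kodaira \cite{Kod} and Morrow \cite{Mo}. The classical
results on the first problem are the following.

\begin{thmsans}[Fujita \cite{Fu}, Winkelmann \cite{Wi}]\ \\
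\noindent \emph{(1)} A smooth acyclic surface is affine.

\noindent \emph{(2)} The quotient of $\mathbb A^5$ by a suitable free action of
the additive group is a smooth contractible fourfold that is not affine.
\end{thmsans}

Winkelmann's fourfold has log Kodaira dimension $\lkd=-\infty$, and Asok and
Doran \cite{AD} produced infinitely many such varieties in each dimension
$n\geq 4$ (see also the survey \cite{AO}). Dimension three is thus the
remaining case of the Topological Problem.

Our main result is that \emph{a smooth acyclic threefold with $\lkd\leq 2$ is
affine} (Theorem \ref{thm:main}). It gives a complete and positive answer to
the Analytic Problem in dimension three (Corollary \ref{cor:C3}); we make no
claim on the isomorphism type of the variety. We do not settle the Topological
Problem for $\lkd=3$. The results of Sections
\ref{sect:boundary}--\ref{sect:detect} hold in that case too, and they give a
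positive answer when there is a completion without triple points (Corollary
\ref{cor:tree}).

Fujita's proof uses the Hodge index theorem to find an effective ample divisor
supported on the whole boundary. In dimension three the intersection form is
cubic, and this argument does not apply. Moreover, the ring $\sO(X)$ of a
quasi-affine threefold need not be finitely generated, so that a point of
$\Spec \sO(X)$ outside $X$ may be invisible on any given model. We regard such
a point as a valuation, and we locate it on the dual complex $\Delta$ of the
boundary.

In Section \ref{sect:boundary} we treat the divisors supported on the boundary
as piecewise linear functions on $\Delta$, among which we distinguish the nef
and the harmonic ones. This dictionary is borrowed from non-archimedean and
tropical geometry (see \cite{BFJ}, \cite{Ca}). In Section \ref{sect:negative}
we introduce the \emph{negative sets} of $\Delta$. They play the role of
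polynomially convex sets, and Proposition \ref{prop:runge} is modelled on
Serre's theorem on the vanishing of the top homology of a Runge domain
\cite{Se}. The core of the paper consists of two facts on a negative set
$\Sigma$ with $H^1(\Sigma)=0$: some harmonic function defined near $\Sigma$ is
not identically zero on $\Sigma$ (Proposition \ref{prop:unit}), and the
components of its zero set in $\Sigma$ are again negative, with vanishing $H^1$
(Proposition \ref{prop:zero}). An infinite descent then shows that our
valuation lies in no such set (Theorem \ref{thm:descent}). Finally, in Section
\ref{sect:main} we use the minimal model program to produce a negative set
with vanishing $H^1$ that does contain it. Only this last step needs the
hypothesis $\lkd\leq 2$.

\section{Acyclic threefolds and their boundary complexes}
\label{sect:boundary}

\subsection{Completions}\

A \emph{variety} is an integral separated scheme of finite type over $\C$.
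Singular cohomology and divisors have rational coefficients. Throughout the
paper $X$ is a smooth acyclic threefold.

\begin{defn}
A \emph{completion} of $X$ is a smooth projective variety $Y\supset X$ such
that $D=Y\setminus X=\sum D_i$ has simple normal crossings and every non-empty
intersection of components of $D$ is connected. These intersections are the
\emph{strata}. The \emph{dual complex} $\Delta$ is the simplicial complex with
a vertex $i$ for each $D_i$, an edge for each double curve
$C_{ij}=D_i\cap D_j$, and a triangle for each triple point.
\end{defn}

\begin{lem}\label{lem:basic}
The variety $X$ is quasi-affine, $\Pic(X)$ is a torsion group and
$\sO(X)^*=\C^*$. Completions exist, and for each of them:

\noindent (1) $H^1(Y)=0$, and the $D_i$ form a basis of $\Pic(Y)_\Q=H^2(Y)$.

\noindent (2) $\Delta$ is connected and acyclic.

\noindent (3) Let $L_i\in H^2(D_i)$ be classes with
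$L_i\cdot C_{ij}=L_j\cdot C_{ij}$ for all double curves. Then there is a
divisor $\ell$ supported on $D$ such that $\ell|_{D_i}$ has class $L_i$ for all
$i$.
\end{lem}

\pf Let $Y\supset X$ be smooth and complete, with simple normal crossing
boundary. The exact sequence of the pair gives $H^1(Y)=0$ and
$\bigoplus\Q D_i\cong H^2(Y)$. This proves (1) and the assertions on $\Pic(X)$
and $\sO(X)^*$. The complement of an affine open subset of $X$ has pure
codimension one, so it is the zero set of a regular function. Hence $X$ is
quasi-affine, and $Y$ can be chosen to be a completion.

Assertion (2) holds because the reduced homology of $\Delta$ is the top weight
part of the cohomology of $X$ (see \cite{De}, \cite{Pa}). As for (3), the $L_i$
come from a class in $H^2(D)$, by the Mayer--Vietoris spectral sequence, and
$H^2(Y)\to H^2(D)$ is onto because $H^3_c(X)=0$. \qed

\subsection{Nef and harmonic functions}\

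We fix a completion. A divisor $\sum a_iD_i$ defines a function on the cone
over $\Delta$, linear on the cone over each simplex, with value $a_i$ at the
vertex $i$. We refer to it as a function on $\Delta$. A sequence of blow-ups of
strata gives a new completion, whose cone complex subdivides the old one; we
call it a \emph{subdivision}. A divisor and its pull-back define the same
function.

\begin{defn}
\noindent (1) A \emph{PL function} is the function defined by a boundary
divisor on some subdivision.

\noindent (2) Let $\varphi$ be a function on an open set $U\subset\Delta$ that
is locally the restriction of a PL function. If $p\in U$ is a rational point,
we represent the germ of $\varphi$ at $p$ by a divisor, on a subdivision having
$p$ as a vertex. We say that $\varphi$ is \emph{nef} (resp.~\emph{harmonic}) if
the restriction of this divisor to $D_p$ is nef (resp.~numerically trivial) for
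all $p$. This does not depend on the choices.
\end{defn}

\begin{rem}
(1) Monomial ideals can be made principal by blowing up strata (see
\cite{Go}). Thus the maximum of two PL functions is a PL function. We write
$\varphi^+=\max(\varphi,0)$.

\noindent (2) A boundary divisor that is nef (resp.~numerically trivial) on a
stratum is nef (resp.~harmonic) on the open star of the corresponding simplex,
since for $p$ in this star $D_p$ maps into the stratum.
\end{rem}

\begin{lem}\label{lem:max}
\noindent (1) The maximum of two nef functions is nef.

\noindent (2) Let $\varphi$ be harmonic on $U$ and let $\sigma$ be a closed
simplex of some subdivision. Then $\varphi$ is linear on every convex,
relatively open subset of $\sigma$ that is contained in $U$.
\end{lem}

\pf (1) Let $\varphi,\varphi'$ be nef. Only the points $p$ with
$\varphi(p)=\varphi'(p)$ need attention. We have
$\max(\varphi,\varphi')=\varphi+(\varphi'-\varphi)^+=\varphi'+(\varphi-\varphi')^+$,
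and the two positive parts restrict to effective divisors on $D_p$ with no
common component. Given a curve in $D_p$, one of the two expressions shows that
the degree on it is non-negative.

\noindent (2) If $\sigma$ is a triangle, the change of slope across a new edge
inside $\sigma$ is measured by the degree of $\varphi$ on the corresponding
toric double curve. If $\sigma$ is an edge $ij$, the change of slope at a new
vertex $p$ is measured by the degree on a general fibre of $D_p\to C_{ij}$.
Hence $\varphi$ is locally linear on the interior of $\sigma$, and we conclude
by continuity. \qed

\subsection{Polarizations of the boundary}\

\begin{defn}
A \emph{polarization} is a boundary divisor $A$, on some subdivision, whose
restriction to every boundary component is ample. It is \emph{generic} if none
of its coefficients is zero.
\end{defn}

\begin{rem}\label{rem:pol}
The coefficients of a polarization may have either sign. On a given
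subdivision the polarizations form an open convex cone, which is not empty by
Lemma \ref{lem:basic} and is stable under the addition of nef functions that
are linear on its simplices. The pull-back of a polarization to a finer
subdivision is a limit of polarizations.
\end{rem}

\begin{lem}\label{lem:plus}
Let $A$ be a polarization on $Y$, and let $Y'$ be a subdivision on which $A^+$
is a divisor. Then $A^+$ is semiample and big, and its support meets the
closure of every surface contained in $X$.
\end{lem}

\pf Suppose that the closure $S\subset Y'$ of an irreducible surface in $X$
misses $\Supp A^+$. For small $\varepsilon>0$, the pull-back of
$\varepsilon D-A$ to a resolution of $S$ is effective, its support is the whole
boundary, and it has non-positive degree on every boundary curve. The boundary
is then negative semidefinite. This is absurd, since an ample divisor of $Y$
supported on $D$ has positive square on $S$. In particular $A^+\neq0$.

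We may assume that $A=P-Q$, with $P,Q$ effective, integral and without common
components. The blow-up $Y^b$ of the ideal $\sO(-P)+\sO(-Q)$ is dominated by
$Y'$ and lies in a $\PP^1$--bundle over $Y$. On $Y^b$ the Cartier divisors $A^+$
and $(-A)^+$ are cut out by two disjoint sections of this bundle. Thus $A^+$
embeds in $Y$, and its normal bundle is the restriction of $\sO(A)$, which is
ample. A non-zero effective Cartier divisor with ample normal bundle is
semiample and big (\cite[III.4.2]{Ha}). \qed

\begin{thm}[Ravindra--Srinivas, {\cite[Theorem 2(a)]{RS}}]\label{thm:RS}
Let $S$ be a general member of a big, base point free linear system on a smooth
projective threefold $Y$. Then the kernel of $\Pic(Y)\to\Pic(S)$ is generated
by the prime divisors that the system contracts to points. \qed
\end{thm}

\begin{lem}\label{lem:lefschetz}
Let $A$ be a generic polarization. Then:

\noindent (1) The set $\{A\geq0\}\subset\Delta$ is connected and acyclic.

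\noindent (2) A PL function that is harmonic on a neighbourhood of $\{A\geq0\}$
vanishes on $\{A\geq0\}$.
\end{lem}

\pf Let $Y'$ be as in Lemma \ref{lem:plus}, and put $M=A^+$.

\noindent (1) Let $D^+$ be the reduced support of $M$ and $\Delta^+$ its dual
complex. Since $A$ is generic, $\{A\geq0\}$ is homotopy equivalent to
$\{A>0\}$, and hence to $\Delta^+$. As $D^+=\lceil\varepsilon M\rceil$, the
Kawamata--Viehweg theorem gives $H^k(Y',\sO(-D^+))=0$ for $k<3$. Thus $D^+$ is
connected and $H^1(D^+,\sO)=H^1(Y',\sO)=0$. The group $H^1(\Delta^+,\C)$ embeds
in $H^1(D^+,\sO)$, so it vanishes. Finally, $H_2(\Delta^+)\subset
H_2(\Delta)=0$.

\noindent (2) Let $\ell$ be the function; we may assume that it is a divisor on
$Y'$. It is numerically trivial on each component of $M$, so $\ell\cdot M=0$ in
$H^4(Y')$. Let $S\in|mM|$ be general, with $m$ sufficiently divisible. Then
$\ell|_S$ has square zero and is orthogonal to the nef and big class $M|_S$, so
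$\ell|_S\equiv0$ by the Hodge index theorem. By Kawamata--Viehweg
$H^1(S,\sO)=0$, and therefore a multiple of $\ell|_S$ is trivial. By Theorem
\ref{thm:RS}, $\ell$ is $\Q$--linearly equivalent to a combination of prime
divisors contracted to points.

A prime divisor that meets $\Supp M$ without being contained in it is not
contracted to a point. This excludes the divisors that meet $X$, by Lemma
\ref{lem:plus}. It also excludes the boundary components with $A(i)=0$, since
by genericity such a vertex has a neighbour where $A>0$. By Lemma
\ref{lem:basic}(1) we get $\ell=\ell_++\ell_-$, where $\ell_\pm$ is supported
on contracted components with $\pm A(i)>0$. The two supports are disjoint, so
$\ell_+$ is numerically trivial on each of its components. Hence $\ell_+^2=0$
and $\ell_+\cdot M=0$. The Hodge index theorem for the form $(\xi,\eta)\mapsto
\xi\cdot\eta\cdot H$, with $H$ ample, gives $\ell_+=0$. \qed

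\section{Negative sets and their units}
\label{sect:negative}

\subsection{The graph surrounding a negative set}\

\begin{defn}
\noindent (1) A subset $\Sigma\subset\Delta$ is \emph{negative} if it is a
connected component of the zero set of a nef PL function $M\geq0$, and some
polarization $A$ is negative at every point of $\Sigma$.

\noindent (2) A \emph{unit} of $\Sigma$ is the germ along $\Sigma$ of a
harmonic function.
\end{defn}

\begin{nota}\label{nota:adapted}
Let $\Sigma$ be negative, and take a subdivision on which $M$ and $A$ are
divisors. Then $\Sigma$ is a full subcomplex. We call its vertices
\emph{inner}, and we call \emph{outer} the other vertices adjacent to it. A
simplex is \emph{mixed} if it has both inner and outer vertices. We write $O$
for the union of the open mixed simplices; it is open in $\Delta$.

Let $G$ be the graph whose vertices are the mixed edges $(i,j)$, with $i$ inner
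and $j$ outer, and whose edges are the mixed triangles. Let $r:G\to\Sigma$ be
the simplicial map $(i,j)\mapsto i$.

After adding to $A$ a large multiple of $M$ and perturbing it (Remark
\ref{rem:pol}), we may assume that $A$ is a generic polarization on this
subdivision, negative at the inner vertices and positive at the outer ones. Let
$\Omega$ be the component of $\{A<0\}$ that contains $\Sigma$. Then
$\partial\Omega\subset O$ is a copy of $G$, and $\overline\Omega$ is the
mapping cylinder of $r$.

By Lemma \ref{lem:max}(2), a unit is the same as a divisor $u$, supported on the
inner and outer vertices, with $u|_{D_i}\equiv0$ for all inner $i$.
\end{nota}

\begin{prop}\label{prop:runge}
In the situation of Notation \ref{nota:adapted}:

\noindent (1) The map $r:G\to\Sigma$ induces an isomorphism in rational
homology.

\noindent (2) Every harmonic function on $O$ is the restriction of a unique
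unit.
\end{prop}

\pf (1) By excision, $H_*(\overline\Omega,\partial\Omega)$ is a direct summand
of $H_*(\Delta,\{A\geq0\})$. The latter vanishes by Lemmas \ref{lem:basic}(2)
and \ref{lem:lefschetz}(1).

\noindent (2) Let $\varphi$ be harmonic on $O$; it is linear on each mixed
simplex. Choose a PL function $\widetilde\varphi$ that agrees with $\varphi$
near $\partial\Omega$, and a finer subdivision on which $\widetilde\varphi$ and
$A^+$ are divisors. For a vertex $p$ of it, let $L_p$ be the class of
$\widetilde\varphi|_{D_p}$ if $p\in\overline\Omega$, and let $L_p=0$ otherwise.
Since $L_p=0$ for $p\in\partial\Omega$, Lemma \ref{lem:basic}(3) applies and
yields a PL function $\ell$. It is harmonic near $\{A\geq0\}$, and so it
vanishes on this set by Lemma \ref{lem:lefschetz}(2). Now
$\widetilde\varphi-\ell$ is harmonic near $\overline\Omega$ and agrees with
$\varphi$ on a non-empty open part of each mixed simplex. By Lemma
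\ref{lem:max}(2) it defines a unit that restricts to $\varphi$.

A unit that vanishes on $O$ extends by zero to a harmonic function on $\Delta$.
This divisor is numerically trivial on every boundary component. Since these
components span $H^2(Y)$, it is zero by the hard Lefschetz theorem. \qed

\subsection{Existence of units}\

\begin{prop}\label{prop:unit}
Let $\Sigma$ be a negative set with $H^1(\Sigma)=0$. Then some unit of $\Sigma$
does not vanish identically on $\Sigma$.
\end{prop}

\pf We use Notation \ref{nota:adapted}. By Proposition \ref{prop:runge}(1), $G$
is a tree; let $n$ be its number of vertices. Let $\mathcal L$ be the space of
continuous functions on $O$ that are linear, with rational coefficients, on
each mixed simplex. For a vertex $w$ of $\Delta$, let $G_w$ be the full
subgraph of $G$ on the mixed edges that contain $w$. A function in
$\mathcal L$ is given by one value for each pair $(w,\Gamma)$, where $\Gamma$
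is a component of $G_w$. We denote the corresponding basis by
$\varphi_{w,\Gamma}$. Each vertex of $G$ lies in two of the $G_w$, and each
edge in exactly one. Therefore $\dim\mathcal L=2n-(n-1)=n+1$.

On the open star of a mixed edge $(i,j)$, a function $\varphi\in\mathcal L$ is
given by a divisor; let $\delta(\varphi)_{ij}$ be its degree on $C_{ij}$. This
defines a linear map $\delta:\mathcal L\to\Q^n$. By Proposition
\ref{prop:runge}(2), $\Ker\delta$ is the space $\mathcal U$ of units. Hence
\begin{equation}\label{eq:index}
\dim\mathcal U=1+\dim\Coker\delta .
\end{equation}
Assume that every unit vanishes on $\Sigma$, that is, is supported on the outer
vertices. We shall embed $\mathcal U$ in the dual of $\Coker\delta$, which
contradicts \eqref{eq:index}.

\emph{Step 1.} For $u=\sum u_jD_j\in\mathcal U$, an inner vertex $i$ and a
component $\Gamma$ of $G_i$, consider the divisor
\[
z_\Gamma(u)=\sum_{(i,j)\in\Gamma}u_jC_{ij}
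\]
on the surface $D_i$. For fixed $u$ and $i$, these divisors lie on disjoint
configurations of curves, and their sum is $u|_{D_i}\equiv0$. So each of them
is orthogonal to all the curves $C_{ij}$ with $j$ outer. By the Hodge index
theorem, the numerical classes of the $z_\Gamma(u)$, for all $u$ and all
$\Gamma\subset G_i$, span a space of dimension at most one.

Let $T$ be the set of inner vertices for which this space is not zero. If
$i\in T$, the curves $C_{ij}$ with $j$ outer are orthogonal to a non-zero
isotropic class, so their intersection matrix is negative semidefinite. By
Zariski's lemma, each $z_\Gamma(u)$ is then either zero, or has all its
coefficients non-zero and of the same sign. Fix one of them, $f_i$, that is
effective and non-zero. Then $D_j\cdot f_i=0$ for $j$ outer, and
$D_k\cdot f_i\geq0$ for $k\neq i$ inner.

\emph{Step 2.} We claim that there is a divisor $\psi=\sum\psi_iD_i$, with $i$
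running over the inner vertices, such that all $\psi_i>0$ and
$\psi\cdot f_i=0$ for all $i\in T$.

The matrix $(-D_k\cdot f_i)_{i,k\in T}$ has non-positive entries off the
diagonal. Since $A\cdot f_i>0$, it sends the positive vector $(-A(k))_{k\in T}$
to a positive vector. Such a matrix is invertible, and its inverse has
non-negative entries. So, if we put $\psi_k=1$ for the inner vertices
$k\notin T$, the equations $\psi\cdot f_i=0$ have a unique solution, and it is
non-negative.

Suppose that $\psi_{i_0}=0$. Then $i_0\in T$, and there is a unit $u$ that is
positive at some outer neighbour of $i_0$. Consider the non-empty set of mixed
edges $(i,j)$ with $\psi_i=0$ and $u_j>0$. We show that it is closed under
adjacency in $G$. Let $(i,j)$ belong to it, and let $\Gamma$ be its component
in $G_i$. By Step 1, $u_{j'}>0$ for every $(i,j')\in\Gamma$. If $(k,j)$ is
adjacent to $(i,j)$, then $D_k\cdot z_\Gamma(u)>0$, whence $D_k\cdot f_i>0$;
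the equation $\psi\cdot f_i=0$ then forces $\psi_k=0$. As $G$ is connected,
$u_j>0$ for all outer $j$. This contradicts $u|_{D_{i_0}}\equiv0$, and the
claim is proved.

\emph{Step 3.} For $u\in\mathcal U$, let $\lambda_u$ be the linear form on
$\Q^n$ with coefficients $\psi_iu_j$. The map $u\mapsto\lambda_u$ is linear,
and it is injective because all $\psi_i>0$. The entry of
$\delta(\varphi_{w,\Gamma})$ at a mixed edge $e$ is $D_w\cdot C_e$ if $e$
belongs to $\Gamma$ or is adjacent to it, and is zero otherwise. It follows
that
\begin{align*}
\lambda_u\bigl(\delta(\varphi_{j,\Gamma})\bigr)
 &=\sum_{(i,j)\in\Gamma}\psi_i\,(u\cdot C_{ij})=0 &&\text{for $j$ outer},\\
\lambda_u\bigl(\delta(\varphi_{i,\Gamma})\bigr)
 &=\psi\cdot z_\Gamma(u)=0 &&\text{for $i$ inner}.
\end{align*}
Thus $\lambda_u$ vanishes on the image of $\delta$, as required. \qed

\subsection{The zero set of a unit}\

\begin{prop}\label{prop:zero}
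Let $\Sigma$ be a negative set and $u$ a unit of $\Sigma$. Then:

\noindent (1) There is a nef PL function $M'\geq0$ whose zero set coincides with
$\Sigma\cap\{u=0\}$ in a neighbourhood of $\Sigma$. In particular, every
component $\Sigma'$ of $\Sigma\cap\{u=0\}$ is negative.

\noindent (2) If $H^1(\Sigma)=0$, then $H^1(\Sigma')=0$.
\end{prop}

\pf (1) In Notation \ref{nota:adapted}, choose $c$ such that $cM>|u|$ on
$\partial\Omega$. Put $M'=\max(u,-u,cM)$ on $\overline\Omega$ and $M'=cM$
elsewhere. This function is nef by Lemma \ref{lem:max}(1).

\noindent (2) Take a subdivision on which $A$, $M$, $M'$, $u$ and $u^+$ are
divisors, and let $r':G'\to\Sigma'$ be the graph of $\Sigma'$. For a vertex $i$
of $\Sigma'$, the effective divisors $p_i=u^+|_{D_i}$ and
$n_i=(-u)^+|_{D_i}$ are disjoint and numerically equivalent. Hence their
connected components have square zero and are mutually orthogonal. By the Hodge
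index theorem they are all numerically proportional. So, if $ik$ is an edge of
$\Sigma'$, either all these components meet $C_{ik}$ or none does.

Let $T\subset\Sigma'$ be the graph formed by the vertices $i$ with $p_i\neq0$
and by the edges that lie in a triangle whose third vertex $j$ has $u_j\neq0$.
Let $G^+$ and $G^-$ be the disjoint subgraphs of $G'$ spanned by the mixed
edges $(i,j)$ with $u_j>0$ and $u_j<0$ respectively. By the preceding
paragraph, every path in $T$ lifts to $G^+$, starting from any given lift of
its origin, and likewise to $G^-$.

Suppose that $T$ contains a circuit $\gamma$. Going around it repeatedly, we
obtain cycles $\gamma^\pm$ in the finite graphs $G^\pm$ with
$r'_*\gamma^\pm=m^\pm\gamma$, where $m^\pm>0$. Then
$m^-\gamma^+-m^+\gamma^-$ is a non-zero class in $H_1(G')$ with zero image in
$H_1(\Sigma')$, against Proposition \ref{prop:runge}(1). Therefore $H^1(T)=0$,
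and $H^1(\Sigma',T)\to H^1(\Sigma')$ is onto.

The function $u$ vanishes on the star of every simplex of $\Sigma'$ that is not
in $T$. Hence $\Sigma'\setminus T$ is open in $\Sigma$. The surjection above
thus factors as
\[
H^1(\Sigma',T)=H^1_c(\Sigma'\setminus T)\longrightarrow H^1(\Sigma)
\longrightarrow H^1(\Sigma'),
\]
and the assertion follows. \qed

\section{Detecting affineness on the boundary}
\label{sect:detect}

\subsection{Bounded valuations}\

\begin{defn}
A Krull valuation $\nu$ of $\C(X)$, trivial on $\C$, is \emph{bounded} if it is
non-negative on $\sO(X)$ and has no centre on $X$. If $H$ is a $\Q$--Cartier
divisor on a complete model of $\C(X)$, then $\nu(H)$ denotes the value of a
local equation of $H$ at the centre of $\nu$. It lies in the value group
tensored with $\Q$.
\end{defn}

\begin{rem}\label{rem:bounded}
(1) If $X$ is not affine, then bounded valuations exist. Indeed, $X$ is then a
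proper open subset of $\Spec\sO(X)$, and it suffices to dominate the local ring
of a point of the complement.

\noindent (2) Let $\nu$ be bounded and let $Y$ be a completion, so that
$\nu(D)>0$. For a PL function $\varphi$, consider the real number
$\inf\{q\in\Q:\nu(\varphi)\leq q\,\nu(D)\}$. It is linear in $\varphi$ and
non-negative on effective divisors, and on each subdivision it vanishes on the
components that do not contain the centre of $\nu$. Hence it is the value of
$\varphi$ at a point $x_\nu\in\Delta$. This point lies in the closed simplex
spanned by the components that contain the centre.
\end{rem}

\begin{lem}\label{lem:point}
Let $\nu$ be a bounded valuation. Then $A(x_\nu)<0$ for every polarization $A$,
and $M(x_\nu)=0$ for every nef PL function $M\geq0$.
\end{lem}

\pf By Lemma \ref{lem:plus}, for suitable $m$ the sheaf $\sO(mA^+)$ is
generated at the centre of $\nu$ by a global section $f$. As $f\in\sO(X)$, we
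get $\nu(mA^+)=-\nu(f)\leq0$. Thus $A(x_\nu)\leq0$ for every polarization. We
apply this to $A+\varepsilon D$, and to $A+kM$ for all $k>0$, where in the
second case $A$ is taken on a subdivision on which $M$ is a divisor. \qed

\begin{thm}\label{thm:descent}
Let $\nu$ be a bounded valuation. If a negative set $\Sigma$ contains $x_\nu$,
then $H^1(\Sigma)\neq0$.
\end{thm}

\pf Suppose that $H^1(\Sigma)=0$. Fix a subdivision in which $\Sigma_0=\Sigma$
is a full subcomplex, and let $\sigma$ run over its closed simplices. Assume
that we have a negative set $\Sigma_k\ni x_\nu$ such that $H^1(\Sigma_k)=0$ and
all the $\Sigma_k\cap\sigma$ are convex.

By Proposition \ref{prop:unit}, some unit $u$ does not vanish identically on
$\Sigma_k$. By Proposition \ref{prop:zero}(1) and Lemma \ref{lem:point},
$u(x_\nu)=0$. Let $\Sigma_{k+1}$ be the component of $\Sigma_k\cap\{u=0\}$ that
contains $x_\nu$. By Proposition \ref{prop:zero}, it is negative and
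$H^1(\Sigma_{k+1})=0$.

By Lemma \ref{lem:max}(2), $u$ is linear on $\Sigma_k\cap\sigma$. So
$\Sigma_{k+1}\cap\sigma$ is either empty or equal to the convex set
$\Sigma_k\cap\sigma\cap\{u=0\}$, and for some $\sigma$ the dimension drops.
With the convention $\dim\emptyset=-1$, the positive integers
$\sum_\sigma\bigl(1+\dim(\Sigma_k\cap\sigma)\bigr)$ form an infinite, strictly
decreasing sequence. This is absurd. \qed

\begin{cor}\label{cor:tree}
If $X$ has a completion without triple points, then $X$ is affine.
\end{cor}

\pf By Lemma \ref{lem:basic}, $\Delta$ is a tree. If $\nu$ were a bounded
valuation and $A$ a polarization, then the component of $\{A\leq0\}$ through
$x_\nu$ would have vanishing $H^1$. This set is negative, as is shown by $A^+$
and $A-\varepsilon D$. \qed

\subsection{The fibre through a bounded valuation}\

We now restate Theorem \ref{thm:descent} in terms of morphisms from $X$ to
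affine varieties. The next lemma shows that a bounded valuation is centred at a
closed point on each of them. Its last step is Fujita's argument \cite{Fu}.

\begin{lem}\label{lem:generic}
For every non-constant $f\in\sO(X)$ there is a polynomial $p\neq0$ such that
the open set $X_{p(f)}$ is affine.
\end{lem}

\pf Take a completion on which $f$ is a morphism to $\PP^1$, and let
$g:Y\to\PP^1$ be its Stein factorization; the base is rational since
$H^1(Y)=0$. Some fibre $\Phi$ of $g$ is supported on $D$. Let $S$ be the
geometric generic fibre. The curve $S\cap D$ supports an ample divisor, with
coefficients of unknown signs. So, by the Hodge index theorem, exactly one of
its connected components is not negative definite. Let $I$ be the set of the
horizontal components $D_i$ that meet $S$ in the other connected components,
and suppose that $I\neq\emptyset$.

A double curve $C_{ij}$ with $i\in I$ and $j\notin I$ is vertical. By Lemma
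\ref{lem:basic}(3) there is $\ell=\sum\ell_iD_i$ with
$\ell|_{D_i}\equiv\Phi|_{D_i}$ for $i\in I$ and $\ell|_{D_i}\equiv0$ otherwise.
Then $\ell\cdot\Phi=0$, and negative definiteness on $S$ gives $\ell_i=0$ for
$i\in I$. Hence $\ell^2=0$. As $\Phi^2=0$, the Hodge index theorem on $Y$ gives
$\ell\equiv c\,\Phi$. Restricting to a horizontal component in $I$ and to one
outside $I$, we find $c=1$ and $c=0$, a contradiction.

Thus $S\cap D$ is connected. Its intersection matrix has a positive eigenvalue,
so by the Perron--Frobenius theorem some combination of its components with
positive coefficients has positive degree on each of them. This divisor is
ample by Nakai's criterion, because $S\setminus D$ contains no complete curve.
Therefore the generic fibre of $g|_X$ is affine, and the result follows by
spreading out. \qed

\begin{nota}\label{nota:fibre}
Let $\phi:X\to V$ be a dominant morphism to a normal affine variety of positive
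dimension, and let $b\in V$ be a closed point. Let $\overline V$ be the
normalization of a projective closure of $V$. We denote by $F_b$ the fibre over
$b$ of a morphism $\overline\phi:Y\to\overline V$ that represents $\phi$, where
$Y$ is smooth, projective and birational to $X$. The group $H^1(F_b)$ does not
depend on $Y$, since a proper birational morphism of smooth varieties has
connected fibres with vanishing $H^1$.
\end{nota}

\begin{prop}\label{prop:fibre}
Let $\nu$ be a bounded valuation and $\phi:X\to V$ as above. Then the centre
$b$ of $\nu$ on $V$ is a closed point. If $\dim\phi^{-1}(b)\leq1$, then
$H^1(F_b)\neq0$.
\end{prop}

\pf Let $f_1,\dots,f_s$ be non-constant generators of $\sO(V)$, and let $p_k$
be polynomials for them as in Lemma \ref{lem:generic}. Choose a finite set
$\mathcal G\subset\sO(X)$ that contains $1$ and the $f_k$, and such that
$\sO(X_{p_k(f_k)})$ is generated by $\mathcal G$ and $1/p_k(f_k)$ for each $k$.
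A valuation that is non-negative on $\mathcal G$ and has no centre on $X$ is
positive on every $p_k(f_k)$. So its centre on $V$ is a closed point. This
applies in particular to $\nu$.

Take a completion $Y$ with a morphism $\overline\phi:Y\to\overline V$, on which
$\mathcal G$ generates an invertible fractional ideal $\sO(N)$. Then $N$ is an
effective nef boundary divisor. By the previous paragraph, on $Y$ and on every
completion that dominates it, $N$ has a positive coefficient along each
boundary component whose image in $\overline V$ is not a point.

Assume now that $\dim\phi^{-1}(b)\leq1$ and $H^1(F_b)=0$. Let $F_0$ be the
connected component of $F_b\cap D$ that contains the centre of $\nu$. The
closure of $\phi^{-1}(b)$ meets $D$ in a finite set, so $H^1(F_0)=0$ by the
Mayer--Vietoris sequence.

\emph{Step 1.} We show that $F_0$ is the zero set of finitely many holomorphic
functions defined in a neighbourhood of it. Let $C$ be an irreducible curve in
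$F_b$ that meets $X$. Take the germ $S$ of a smooth analytic surface that meets
$F_b$ only at a general point of $C$. Over a small neighbourhood of $b$, it
defines a divisor of $Y$ that is finite over $V$. The maps
\[
R^1\overline\phi_*\sO\bigl((m-1)S\bigr)_b\longrightarrow
R^1\overline\phi_*\sO(mS)_b
\]
are then surjections of noetherian modules, and so they are bijective for large
$m$. For such $m$, a generator of $\sO_S(mS)$ lifts to a section $h_C$ of
$\sO(mS)$ near $F_b$. The function $h_C$ is holomorphic near the compact
connected set $F_0$, and hence is constant on it; we subtract this constant.
As $h_C$ has a pole on $C$, it has only finitely many zeros on $C$. The
functions $h_C$, together with the generators of the ideal of $b$, have the
required property.

\emph{Step 2.} These functions define a coherent ideal on $Y$ with zero set
$F_0$, which is algebraic by GAGA. After blowing up, we may assume that it is
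$\sO(-E)$, where $E$ is an effective boundary divisor on a completion. We
still have $H^1(F_0)=0$. Now $F_0=\Supp E$, and $-E$ is nef on $F_0$. The dual
complex $\Sigma_0$ of $F_0$ is connected, and $H^1(\Sigma_0)\subset
H^1(F_0)=0$.

A boundary component that meets $F_0$ without being contained in it is not
mapped to a point. Adding a large multiple of $N$ to an ample boundary divisor,
we obtain an ample boundary divisor $A_0$ that is positive at all these
neighbours of $\Sigma_0$. Choose $k$ such that $A_0-kE$ is negative on
$\Sigma_0$. An irreducible curve in $D$ contracted by $\overline\phi$ is either
contained in $F_0$ or disjoint from it. Hence $(A_0-kE)|_D$ is ample over
$\overline V$. Let $N_\infty$ be the pull-back of the hyperplane at infinity of
$\overline V$. Then
\[
A=A_0-kE+k'N_\infty
\]
is a polarization for large $k'$. It is negative on $\Sigma_0$ and positive at
its neighbours.

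Let $\Sigma$ be the component of $\{A\leq0\}$ that contains $\Sigma_0$. It
retracts onto $\Sigma_0$, and it is negative, as is shown by $A^+$ and
$A-\varepsilon D$. The point $x_\nu$ lies in a closed simplex with a vertex in
$\Sigma_0$, and $A(x_\nu)<0$ by Lemma \ref{lem:point}. Thus $x_\nu\in\Sigma$,
which contradicts Theorem \ref{thm:descent}. \qed

\section{The Affineness Theorem}
\label{sect:main}

\subsection{Extremal contractions}\

We use the minimal model program and the abundance theorem for log canonical
threefolds (see \cite{Ko+}, \cite{KMM}), with the terminology of \cite{KM}.
Recall that $\lkd(X)=\kappa(Y,K_Y+D)$ for any completion $Y$.

\begin{prop}\label{prop:mmp}
Assume that $\lkd(X)\leq2$, and let $Y$ be a completion. There are birational
contractions $Y=W_0\dashrightarrow W_1\dashrightarrow\cdots\dashrightarrow W_n$
of projective $\Q$--factorial klt threefolds, and morphisms with connected
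fibres $\pi_j:W_j\to Z_j$ onto normal projective varieties, such that:

\noindent (1) For $j<n$, $\pi_j$ is birational and $W_{j+1}\to Z_j$ is a
morphism, while $\dim Z_n<3$.

\noindent (2) If $B_j$ is the push-forward of $D$, then $(W_j,B_j)$ is log
canonical, and $-\bigl(K_{W_j}+(1-\varepsilon)B_j\bigr)$ is $\pi_j$--ample for
all small $\varepsilon>0$.
\end{prop}

\pf Run the $(K_Y+D)$--minimal model program. Its steps satisfy (2), so we are
done if it ends with a Mori fibre space. Otherwise, by abundance, it ends with
a dlt pair $(W,B)$ and a fibration $W\to Z$ such that $\dim Z=\lkd(X)\leq2$ and
$K_W+B$ is $\Q$--linearly trivial over $Z$. We continue with the program for
the klt pair $(W,\frac12B)$ over $Z$. Its steps are $(K+B)$--trivial and
$B$--positive, so they also satisfy (2). The divisor $D$ is big by Lemma
\ref{lem:basic}(1), and so are its push-forwards. Hence $-B_j$ is never nef
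over $Z$, and this program ends with a Mori fibre space. \qed

\begin{lem}\label{lem:toroidal}
Let $W$ be a projective $\Q$--factorial klt threefold, $B$ a reduced divisor
with $(W,B)$ log canonical, and $H_1,\dots,H_s$ divisors supported on $B$.
There is a projective birational morphism $\mu:W'\to W$, with $W'$ normal, such
that:

\noindent (1) The positive and negative parts of each $\mu^*H_k$ are disjoint.

\noindent (2) For small $\varepsilon>0$, the divisor $\Theta$ defined by
$K_{W'}+\Theta=\mu^*\bigl(K_W+(1-\varepsilon)B\bigr)$ is effective, and
$(W',\Theta)$ is klt.
\end{lem}

\pf Write a multiple of $H_1$ as $P-Q$, with $P,Q$ effective Cartier divisors
without common components. Let $\mu$ be the normalized blow-up of
$\sO(-P)+\sO(-Q)$. It satisfies (1) for $H_1$. Its fibres have dimension at
most one, so each exceptional divisor dominates a curve in $P\cap Q$. At a
general point of this curve the log canonical pair $(W,B)$ has two boundary
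branches, and is therefore toroidal (\cite[Theorem 4.15]{KM}). Since the ideal
is monomial there, we get $K_{W'}+B'=\mu^*(K_W+B)$, where $B'$ is the reduced
inverse image of $B$. Then $\Theta=B'-\varepsilon\mu^*B$ is effective, and
$(W',\Theta)$ is klt because $(W,(1-\varepsilon)B)$ is. We pass to a small
$\Q$--factorialization of $W'$ and repeat the construction with
$H_2,\dots,H_s$. \qed

\begin{nota}\label{nota:flat}
Let $W=W_j$. The map $X\dashrightarrow W$ is defined outside a set of dimension
at most one. By Lemma \ref{lem:basic}, each class $H\in\Pic(W)_\Q$ has a unique
representative $H^\flat$ whose pull-back to the domain of definition is zero.
It is supported on $B_j$, because every other prime divisor of $W$ comes from
$X$.

If $H^\flat$ is Cartier and base point free, we put
$L(H)=H^0\bigl(W,\sO(H^\flat)\bigr)\subset\C(X)$. Then $L(H)\subset\sO(X)$, and
the common zero set of $L(H)$ in $X$ has dimension at most one. For every
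valuation $\nu$ we have
\begin{equation}\label{eq:min}
\nu(H^\flat)=-\min\{\nu(f):f\in L(H)\}.
\end{equation}
If $W'$ satisfies Lemma \ref{lem:toroidal}(1) for $H^\flat$, then $1$ and
$L(H)$ together define a morphism from $W'$ to a projective space.
\end{nota}

\begin{thm}[Koll\'ar, {\cite[Theorem 7.1]{Ko}}]\label{thm:kollar}
Let $g$ be a surjective morphism of smooth projective varieties whose general
fibre is $\PP^1$. Then $R^1g_*\sO=0$. \qed
\end{thm}

\begin{rem}\label{rem:exp}
Let $g$ be a proper morphism with $g_*\sO=\sO$. By the exponential sequence,
$R^1g_*\Z$ embeds in the analytic sheaf $R^1g_*\sO$. So, if $R^1g_*\sO=0$, then
all the fibres of $g$ have vanishing $H^1$.
\end{rem}

\subsection{Proof of the theorem}\

\begin{thm}[Affineness Theorem]\label{thm:main}
Let $X$ be a smooth complex threefold with $H^i(X,\Q)=0$ for all $i>0$. If
$\lkd(X)\leq2$, then $X$ is affine.
\end{thm}

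\pf Suppose that $X$ is not affine, and let $\nu$ be a bounded valuation. We
shall construct $\phi:X\to V$ such that the centre $b$ of $\nu$ satisfies
$\dim\phi^{-1}(b)\leq1$ and $H^1(F_b)=0$, against Proposition \ref{prop:fibre}.

Take the sequence of Proposition \ref{prop:mmp}, and consider the linear maps
$\lambda_j(H)=\nu(H^\flat)$ on $\Pic(W_j)_\Q$. By \eqref{eq:min},
$\lambda_j\leq0$ on the ample cone. Since this cone is open, either
$\lambda_j=0$, or $\lambda_j<0$ on all ample classes. We have $\lambda_0\neq0$,
because $\nu(D)>0$. Let $j$ be the largest index with $\lambda_j\neq0$, and drop
it from the notation, so that we have $\pi:W\to Z$ and $\lambda\neq0$. If
$j<n$, then $\lambda_j$ and $\lambda_{j+1}=0$ agree on the classes that come
from $Z$. Hence one of the following two cases occurs.

\medskip
\noindent\emph{Case 1: $\lambda$ vanishes on $\pi^*\Pic(Z)$.}
Let $H_1$ be a very ample class on $W$, and $H_2$ the pull-back of a very ample
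class on $Z$, both sufficiently divisible. Let $R\subset\sO(X)$ be the integral
closure in $\C(X)$ of the algebra generated by $L(H_1)$ and $L(H_2)$, and put
$V=\Spec R$. Then $\phi:X\to V$ is birational. As $\lambda(H_1)<0$, all the
elements of $L(H_1)$ vanish at $b$, and so $\dim\phi^{-1}(b)\leq1$. As
$\lambda(H_2)=0$, some element of $L(H_2)$ does not vanish at $b$, and so
$V\dashrightarrow Z$ is a morphism on a neighbourhood $U$ of $b$.

Apply Lemma \ref{lem:toroidal} to $H_1^\flat$ and $H_2^\flat$. By Notation
\ref{nota:flat}, an open subset of $W'$ has a projective birational morphism
$g$ onto $U$. The curves contracted by $g$ are contracted in $Z$, so
$-(K_{W'}+\Theta)$ is $g$--nef. It is also $g$--big, since $g$ is birational.
The relative Kawamata--Viehweg theorem gives $R^1g_*\sO=0$. Since $W'$ has
rational singularities, the same holds for a resolution of $U$. Thus
$H^1(F_b)=0$ by Remark \ref{rem:exp}.

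\medskip
\noindent\emph{Case 2: $1\leq\dim Z\leq2$, and $\lambda$ does not vanish on
$\pi^*\Pic(Z)$.}
Let $H$ be the pull-back of a sufficiently divisible very ample class on $Z$.
As before, $\lambda(H)<0$. Let $R$ be the integral closure in $\C(X)$ of the
algebra generated by $L(H)$, and put $V=\Spec R$. Again $L(H)$ vanishes at $b$,
so $\dim\phi^{-1}(b)\leq1$. The field $\C(V)$ is algebraically closed in
$\C(X)$ and contains $\C(Z)$, and $\dim V\leq\dim Z+1$.

\noindent (a) Suppose that $\dim V=1$. Then $\phi^{-1}(b)$ is empty. A function
on $V$ with its only pole at $b$ is regular on $X$ and has negative value under
$\nu$. So this case does not occur.

\noindent (b) Suppose that $\dim V=2$. Apply Lemma \ref{lem:toroidal} to
$H^\flat$. An open subset of $W'$ is proper over $V$. Its general fibre $C$ is a
smooth curve that is contracted in $Z$, but not in $W$, and is not contained in
$\Theta$. Hence $K_{W'}\cdot C\leq(K_{W'}+\Theta)\cdot C<0$, and $C\cong\PP^1$.
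Let $\widetilde V\to\overline V$ be a resolution whose fibre $T$ over $b$ is a
curve with simple normal crossings. By Theorem \ref{thm:kollar} and Remark
\ref{rem:exp}, $H^1(F_b)=H^1(T)$.

If $H^1(T)\neq0$, then $\omega_T$ has a non-zero section. The surface
$\widetilde V$ is rationally dominated by $Y$, so
$H^1(\widetilde V,\omega_{\widetilde V})=0$. The section is therefore the
residue of a non-zero $2$--form on $\widetilde V$ with logarithmic poles along
$T$. No divisor of $X$ lies over $b$, so the pull-back of this form is regular
on $X$. It is thus a non-zero element of $H^0\bigl(Y,\Omega^2_Y(\log D)\bigr)$.
By \cite{De} this space embeds in $H^2(X,\C)=0$. We conclude that
$H^1(F_b)=0$.

\noindent (c) Suppose that $\dim V=3$. Then $\dim Z=2$, and the generic fibre of
$\pi$ is a conic on which $B$ has degree at most two. The restriction of
$H^\flat$ to this conic has degree zero. It is not the zero divisor, since
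otherwise $L(H)\subset\C(Z)$. So it is supported on two rational points, and we
can write $\C(X)=\C(Z)(w)$ with $L(H)\subset\C(Z)\,w^k$ for some $k>0$. It
follows that $R$ is a graded subring of $\C(Z)[w]$, with $R_0=\C$, and that $b$
is the vertex of $V$.

Let $\widetilde V\to V$ be a $\C^*$--equivariant resolution, and compute $F_b$
on it. The action contracts $V$ to $b$, so restriction is an isomorphism of
mixed Hodge structures $H^1(\widetilde V)\cong H^1(F_b)$. The left side has
weights at least one, and the right side has weights at most one. Hence every
class extends to a smooth projective model of $\C(X)$. As $H^1(Y)=0$, we get
$H^1(F_b)=0$. \qed

\subsection{Algebraic structures on $\C^3$}\

\begin{thm}[Sakai, {\cite{Sa}}]\label{thm:sakai}
If a smooth quasi-projective variety $U$ of dimension $n$ receives a holomorphic
map from $\C^n$ that has rank $n$ at some point, then $\lkd(U)<n$. \qed
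\end{thm}

\begin{cor}\label{cor:C3}
\noindent (1) A smooth acyclic threefold that receives a holomorphic map from
$\C^3$ of generic rank three is affine.

\noindent (2) Every algebraic variety that is biholomorphic to $\C^3$ is
affine. In particular, its ring of regular functions is finitely generated.

\noindent (3) If $Y$ is a projective threefold and $D\subset Y$ is a closed
analytic subset such that $Y\setminus D$ is biholomorphic to $\C^3$, then
$Y\setminus D$ is an affine variety.
\end{cor}

\pf Assertion (1) follows from Lemma \ref{lem:basic} and Theorems
\ref{thm:sakai} and \ref{thm:main}. Assertion (2) is a particular case of it,
and (3) follows from (2) because $D$ is algebraic by Chow's theorem. \qed

\begin{thebibliography}{99}

\bibitem{AD} A.~Asok and B.~Doran, \emph{On unipotent quotients and some
$\mathbb A^1$-contractible smooth schemes}, Int. Math. Res. Pap. (2007),
arXiv:math/0703137.

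\bibitem{AO} A.~Asok and P.~A.~{\O}stv{\ae}r, \emph{$\mathbb A^1$-homotopy
theory and contractible varieties: a survey}, arXiv:1903.07851.

\bibitem{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Singular semipositive
metrics in non-Archimedean geometry}, J. Algebraic Geom. \textbf{25} (2016),
77--139.

\bibitem{Ca} D.~Cartwright, \emph{Tropical complexes}, Manuscripta Math.
\textbf{163} (2020).

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES
\textbf{40} (1971), 5--57, and \textbf{44} (1974), 5--77.

\bibitem{Fu} T.~Fujita, \emph{On the topology of non-complete algebraic
surfaces}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{29} (1982), 503--566.

\bibitem{Go} R.~Goward, \emph{A simple algorithm for principalization of
monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4805--4812.

\bibitem{Op} R.~V.~Gurjar et al., \emph{Open problems on open algebraic
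varieties}, arXiv:alg-geom/9506006.

\bibitem{Ha} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties},
Lecture Notes in Math. 156, Springer, 1970.

\bibitem{KMM} S.~Keel, K.~Matsuki and J.~McKernan, \emph{Log abundance theorem
for threefolds}, Duke Math. J. \textbf{75} (1994), 99--119; corrections, ibid.
\textbf{122} (2004), 625--630.

\bibitem{Kod} K.~Kodaira, \emph{Holomorphic mappings of polydiscs into compact
complex manifolds}, J. Differential Geom. \textbf{6} (1971/72), 33--46.

\bibitem{Ko} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I},
Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem{Ko+} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic
threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Univ. Press, 1998.

\bibitem{Mo} J.~Morrow, \emph{Compactifications of $\C^2$}, Bull. Amer. Math.
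Soc. \textbf{78} (1972), 813--816.

\bibitem{Ne} A.~Neeman, \emph{Steins, affines and Hilbert's fourteenth
problem}, Ann. of Math. \textbf{127} (1988), 229--244.

\bibitem{Pa} S.~Payne, \emph{Boundary complexes and weight filtrations},
Michigan Math. J. \textbf{62} (2013), 293--322.

\bibitem{Ra} C.~P.~Ramanujam, \emph{A topological characterisation of the
affine plane as an algebraic variety}, Ann. of Math. \textbf{94} (1971),
69--88.

\bibitem{RS} G.~V.~Ravindra and V.~Srinivas, \emph{The Grothendieck--Lefschetz
theorem for normal projective varieties}, J. Algebraic Geom. \textbf{15}
(2006), 563--590.

\bibitem{Sa} F.~Sakai, \emph{Degeneracy of holomorphic maps with ramification},
Invent. Math. \textbf{26} (1974), 213--229.

\bibitem{Se} J.-P.~Serre, \emph{Une propri\'et\'e topologique des domaines de
Runge}, Proc. Amer. Math. Soc. \textbf{6} (1955), 133--134.

\bibitem{Wi} J.~Winkelmann, \emph{On free holomorphic $\C$-actions on $\C^n$
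and homogeneous Stein manifolds}, Math. Ann. \textbf{286} (1990), 593--612.

\end{thebibliography}

\end{document}
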